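\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Os}{\mathcal{O}_\ell}
\newcommand{\Of}{\mathcal{O}_\lambda}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}

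\begin{document}
\title[Non-uniqueness and dissipation without vorticity]{Non-uniqueness and anomalous dissipation without vorticity for the compressible Euler-Maxwell and Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct H\"older continuous entropy solutions of the three-dimensional isentropic Euler-Maxwell and Euler equations that have neither shocks nor vorticity, and yet dissipate energy and are not determined by their initial data. For every $\beta<\frac16$, each smooth irrotational solution (subluminal, in the Euler-Maxwell case) is a $C^\beta$ limit of irrotational entropy solutions whose initial data admit a continuum of such solutions. The dissipation can be chosen to vanish or to be strictly positive. Earlier H\"older entropy solutions had exponents below $\frac17$ and were built from vortical flows. Our convex integration scheme uses only sound waves. They have many directions and random phases, and are corrected by a normal form of high order.
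\end{abstract}
\maketitle

\section{Introduction}

We study the isentropic Euler-Maxwell system for electrons on $[0,T]\times\T^3$, where $\T^3=(\R/2\pi\Z)^3$:
\begin{equation}\label{EM}
\left\{\begin{aligned}
&\partial_tn+\Div m=0,\\
&\partial_tm+\Div(m\otimes u)+\nabla p(n)=-(nE+m\times B),\\
&\partial_tE-\nabla\times B=m,\qquad \Div E=h-n,\\
&\partial_tB+\nabla\times E=0,\qquad\ \Div B=0.
\end{aligned}\right.
\end{equation}
Here $n>0$ is the density, $u$ the velocity, $m=nu$ the momentum, and $h=h(x)$ a smooth ion density. The pressure $p\in C^\infty(0,\infty)$ satisfies $p'>0$, and $c=\sqrt{p'(n)}$ is the sound speed. The speed of light is $1$. Let $P$ solve $nP'-P=p$ and put $\eta=\frac12n|u|^2+P(n)$. The energy dissipation $D$ of a weak solution is the distribution given by
\begin{equation}\label{energy}
\partial_t\Big(\eta+\frac{|E|^2+|B|^2}2\Big)+\Div\big((\eta+p)u+E\times B\big)=-D.
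\end{equation}
An \emph{entropy solution} is a weak solution with $D\geqslant0$. A solution is \emph{irrotational} if
\begin{equation}\label{irrot}
\nabla\times u=B
\end{equation}
in the sense of distributions. Smooth solutions propagate this condition. The isentropic Euler equations are the first two lines of \eqref{EM} with $E=B=0$, and for them \eqref{irrot} reads $\nabla\times u=0$.

For the incompressible Euler equations, convex integration began with De Lellis and Sz\'ekelyhidi \cite{DS10,DS13} and led to the proof of Onsager's conjecture \cite{Isett18,BDSV19}. The local energy inequality is harder to impose. Isett \cite{Isett22} obtained it for H\"older solutions, and De Lellis and Kwon \cite{DK22} reached every exponent below $\frac17$. Giri, Kwon and Novack \cite{GKN} reached $\frac13$ on an $L^3$-based scale.

For compressible flow, an entropy solution agrees with a Lipschitz solution having the same data \cite{Daf}, but bounded entropy solutions are in general not unique \cite{DS10,CDK15,BM26}. Giri and Kwon \cite{GK22} constructed non-unique and dissipative entropy solutions of the Euler equations in $C^\beta$ for $\beta<\frac17$. Mao and Qu \cite{MQ23} did the same for \eqref{EM}, with fields in $C^{1,\beta}$. They recently reached every $\beta<\frac13$ for the Euler equations, without the entropy inequality \cite{MQ26}.

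All these constructions superpose shear-type oscillations, which carry vorticity. Irrotational flow is much more rigid. It is the class in which small localized smooth solutions of Euler-Maxwell systems on the whole space exist globally \cite{GM14,GIP16}, and Elling \cite{Ell15} suggested that vorticity is what causes non-uniqueness for the Euler equations. In one space dimension, where there is no vorticity, bounded convex integration solutions of the $p$-system with an entropy condition appeared recently in \cite{Kru26,psys}. We know of no earlier example of a \emph{continuous} irrotational entropy solution that dissipates energy, or of two such solutions with the same data.

\subsection{Main results}
We show that sound waves alone produce both phenomena, at a higher regularity than $\frac17$. H\"older norms are taken jointly in $(t,x)$.

\begin{thm}\label{thm1}
Let $(\bar n,\bar m,\bar E,\bar B)$ be a smooth irrotational solution of \eqref{EM} on $[0,T]\times\T^3$ with $\bar n>0$ and
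\begin{equation}\label{sublum}
|\bar u|+c(\bar n)<1.
\end{equation}
Let $0<\beta<\frac16$, $\varsigma>0$ and $0<T_0<T$, and let $D_0\geqslant0$ be a smooth function on $[0,T]\times\T^3$. Then there are $\mu>0$ and a continuum of distinct entropy solutions $(n,m,E,B)$ of \eqref{EM} on $[0,T]\times\T^3$ such that
\begin{enumerate}
\item $\|(n,m)-(\bar n,\bar m)\|_{C^\beta}+\|(E,B)-(\bar E,\bar B)\|_{C^{1,\beta}}\leqslant\varsigma$;
\item each of them is irrotational;
\item each of them satisfies \eqref{energy} with $D=\mu D_0$;
\item they all coincide on $[0,T_0]\times\T^3$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm2}
The same statement holds for the isentropic Euler equations, for every smooth irrotational solution $(\bar n,\bar m)$ with $\bar n>0$ and without the assumption \eqref{sublum}.
\end{thm}

The choice $D_0=0$ gives non-unique solutions with the local energy equality. The choice $D_0=1$ gives non-unique solutions that dissipate strictly everywhere. The background may be a constant equilibrium with $c<1$, for any $T$, or the local solution with any smooth irrotational data satisfying \eqref{sublum}.

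In \cite{GK22,MQ23} the density is smooth and is prescribed initially. Here it is only H\"older continuous, and this is unavoidable. If $n$ is smooth and $B\in C^{1,\beta}$, then \eqref{irrot} and the continuity equation form an elliptic system for $m$, so the solution is Lipschitz and unique.

We do not claim that $\frac16$ is sharp. Energy is conserved for $\beta>\frac13$ by the commutator argument of \cite{FGSW17}, and the spectrum of acoustic turbulence predicted by Zakharov and Sagdeev \cite{ZS70} corresponds to $\beta=\frac14$. Also, our solutions conserve mass and momentum. We do not impose Bernoulli's law, which replaces the momentum equation in the potential flow model of \cite{Ell15}.

The main obstacle is that a sound wave resonates with itself. A wave of amplitude $a$ produces a useful mean flux of size $a^2$, but also a second harmonic of the same size, which a linear correction cannot remove. We therefore split the wave into about $\delta^{-2}$ waves of amplitude $a\delta$, with directions $\delta$ apart and independent random phases. The mean fluxes still add up to $a^2$, while the harmonics add up to only $a^2\delta$. Two different waves do not resonate, but their interaction has a divisor as small as $\delta^2$. We remove these interactions by a normal form organized by angular clusters, which works as long as $\delta\gg a$. The remaining error is essentially $a^3$.

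The exponent arises as follows. The next wave has amplitude about $a^{3/2}$, so with amplitudes $\lambda_q^{-\beta}$ the frequencies satisfy $\lambda_{q+1}\approx\lambda_q^{3/2}$. The transport error $a\lambda_q/\lambda_{q+1}$ is then below $a^3$ when $\beta<\frac16$. The entropy inequality costs nothing further, because sound waves carry an energy flux already at quadratic order.

Several ingredients are borrowed. The relaxed energy balance with a reserve of unresolved energy, and the use of a bifurcating induction, follow \cite{Isett22,DK22,GK22}. Generating the perturbation from electromagnetic potentials and adding a time corrector are ideas of \cite{MQ23}. Normal forms for wave equations go back to Shatah \cite{Sha85}. Random phases are classical in wave turbulence \cite{ZS70} and in sup norm bounds for trigonometric sums \cite{SZ54}.

\subsection{Organization of the paper}
Section \ref{S2} states the inductive propositions. Section \ref{S3} mollifies the flow and rewrites its error as the flux of a field of sound waves. The perturbation is constructed in Section \ref{S4} and estimated in Section \ref{S5}, and the new errors are treated in Section \ref{S6}. Sections \ref{S7}--\ref{S9} prove the propositions, construct a starting tuple and prove the theorems. Two standard tools are recorded in the appendices.

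\section{Induction scheme}\label{S2}

To treat both theorems together, we multiply the Lorentz force in \eqref{EM} by a constant $\kappa\in\{0,1\}$ and replace \eqref{irrot} by $\nabla\times u=\kappa B$. When $\kappa=0$ the fields are auxiliary. In both cases we fix a smooth irrotational solution $\bar V$ satisfying \eqref{sublum}; Section \ref{S9} explains why this is no restriction for $\kappa=0$.

Write $U=(n,m)$, $V=(n,m,E,B)$ and $\|V\|_*=\|U\|_{C^\beta}+\|(E,B)\|_{C^{1,\beta}}$. We denote by $\partial$ the space-time gradient, by $\|\cdot\|_k$ the norm of $C^k([0,T]\times\T^3)$, and by $\langle\cdot\rangle$ the spatial mean. After decreasing $\varsigma$, the states within $2\varsigma$ of the range of $\bar U$ form a compact set $\mathcal K$ on which $n>0$ and $|u|+c<1$.

A \emph{defect} is a field $Z=(R,e,f,v)$ with values in $\Sym\times\R\times\R^3\times\R^3$, where $\Sym$ is the space of symmetric $3\times3$ matrices. Put
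\begin{align*}
\cL Z&=(\Div R,\ \partial_te+\Div f,\ \nabla\times v),\\
\Phi(U)&=\big(m\otimes u+p\Id,\ \eta,\ (\eta+p)u,\ u\big),\\
\cE(V)&=\cL\Phi(U)+\big(\partial_tm+\kappa(nE+m\times B),\ \kappa\,m\cdot E+D,\ -\kappa B\big).
\end{align*}
The components of $\cE(V)=0$ are the momentum equation, the energy balance of the fluid, and irrotationality.

\begin{df}
A smooth pair $(V,Z)$ with $n>0$ is a \emph{relaxed flow} with dissipation $D$ if $V$ satisfies the continuity equation and the four Maxwell equations exactly, and $\cE(V)+\cL Z=0$.
\end{df}

We next describe the defects that sound waves can produce. Let $\Gamma=np''/(2c^2)$. For $Q=(\Sigma,\mathbf j)\in\Sym\times\R^3$ and $e=\tr\Sigma$, set
\begin{equation}\label{defT}
\cT(U)Q=\Big(\Sigma+\Gamma e\Id,\ e,\ eu+(\Sigma+\Gamma e\Id)u+c\,\mathbf j,\ -\frac{\mathbf j}{nc}\Big).
\end{equation}
By Lemma \ref{algebra} below, a wave of unit energy in the direction $\omega\in\mathbb S^2$ corresponds to $Q_\omega=(\omega\otimes\omega,\omega)$. An isotropic field of waves corresponds to a multiple of $Q_{\rm iso}=(\frac13\Id,0)$. With $e_*=n^{4/3}c$ and $p_*=(\frac13+\Gamma)e_*$, we define
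\begin{equation}\label{Zstar}
Z_*(U)=\cT(U)(e_*Q_{\rm iso})=\big(p_*\Id,\ e_*,\ (e_*+p_*)u,\ 0\big).
\end{equation}

Choose $\sigma\in(\beta,\frac16)$, then $b\in(1,\frac32)$ with $1-\frac1b>2\sigma$, and then $\ep>0$ and $K$ with
\begin{equation}\label{param}
5\ep<\min\Big\{\beta,\ \sigma-\beta,\ \sigma(3-2b),\ 1-\frac1b-2\sigma\Big\},\qquad K=\lceil1/\ep\rceil+2.
\end{equation}
For a large $\lambda_0$ let
\[
\lambda_q=\lambda_0^{b^q},\qquad a_q=\lambda_q^{-\sigma},\qquad \ell_q=\pi/\lceil\lambda_q\lambda_{q+1}^\ep\rceil .
\]
The inductive estimates on a relaxed flow $(V_q,Z_q)$ are
\begin{align}
&\|V_q-\bar V\|_*\leqslant\varsigma-\lambda_q^{-\ep},\qquad \|V_q\|_k\leqslant\lambda_q^k\quad(1\leqslant k\leqslant K),\label{ind1}\\
&Z_q=a_{q+1}^2Z_*(U_q)+\mathring Z_q,\qquad\|\mathring Z_q\|_k\leqslant a_{q+1}^2\lambda_q^{k-\ep}\quad(0\leqslant k\leqslant K).\label{ind2}
\end{align}
Fix $T_1\in(T_0,T)$.

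\begin{pp}[Inductive proposition]\label{P1}
Let $\lambda_0$ be large enough, independently of $q$ and $D$. For each $q\geqslant0$ there is a finite set $\cJ_q$ with the following property. To every relaxed flow $(V_q,Z_q)$ satisfying \eqref{ind1}--\eqref{ind2} corresponds a set $\Omega\subset(\mathbb S^1)^{\cJ_q}$ of Haar probability at least $1-\lambda_{q+1}^{-1}$. Each $z\in\Omega$ and $s\in\{\pm1\}$ determine a relaxed flow $(V_{q+1},Z_{q+1})$ with the same $D$, which satisfies \eqref{ind1}--\eqref{ind2} at step $q+1$ and
\begin{equation}\label{incr}
\|V_{q+1}-V_q\|_*\leqslant\lambda_{q+1}^{-\ep}.
\end{equation}
\end{pp}

\begin{pp}[Bifurcation]\label{P2}
The construction in Proposition \ref{P1} satisfies
\begin{equation}\label{bif}
\big|\langle(n_{q+1}-n_q)(T)\cos x_1\rangle-s\,a_{q+1}^3\big|\leqslant\lambda_{q+1}^{-1}.
\end{equation}
Suppose that two flows at step $q$ coincide on $[0,t_*]$, where $T_0\leqslant t_*\leqslant T_1$, and that the same $z$ is used for both. Then the new flows coincide on $[0,t_*-3\ell_q]$, whatever the signs $s$.
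\end{pp}

In Sections \ref{S3}--\ref{S7} we fix $q$ and write
\[
\lambda=\lambda_{q+1},\qquad a=a_{q+1},\qquad\ell=\ell_q,\qquad\delta=a\lambda^\ep .
\]
By \eqref{param},
\begin{equation}\label{rel}
\lambda^{-1}\leqslant(\lambda\ell)^{-1}\leqslant a^2,\qquad(\ell\lambda_q)^K\lesssim a^3,\qquad\delta^3\leqslant a_{q+2}^2\lambda^{-2\ep}.
\end{equation}
Implicit constants never depend on $q$, $\lambda_0$, $D$ or on summation indices, and $o(1)$ refers to $\lambda_0\to\infty$. We use two notations, for slowly and for rapidly varying functions:
\begin{align*}
F=\Os(A)\quad&\text{if}\quad|\partial^kF|\leqslant C_kA\ell^{-k}\ \text{ for all }k\geqslant0,\\
F=\Of(A)\quad&\text{if}\quad|\partial^kF|\leqslant CA\lambda^k\ \text{ for }0\leqslant k\leqslant K.
\end{align*}
Both are multiplicative, the first implies the second, and both classes with $A=1$ are stable under composition with smooth functions. We call a function \emph{negligible} if it is $\Of(\delta^3)$.

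\section{Mollification}\label{S3}

Extend $V_q$ and $\mathring Z_q$ slightly beyond $t=0$ and $t=T$ by a reflection of order $K$. Convolve them at scale $\ell$ with a smooth kernel that is supported in the unit ball of $\R^4$, has integral one, and has vanishing moments of orders $1,\dots,K$. Call the results $V_\ell$ and $\mathring Z_\ell$. From \eqref{ind1}, \eqref{ind2} and \eqref{rel},
\begin{equation}\label{moll}
\begin{gathered}
V_q-V_\ell=\Of(a^3),\qquad\mathring Z_q-\mathring Z_\ell=\Of(a^3),\\
V_\ell=\Os(1),\qquad\partial U_\ell=\Os(\ell^{\beta-1}),\qquad\mathring Z_\ell=\Os(a^2\lambda_q^{-\ep}).
\end{gathered}
\end{equation}
Moreover $U_\ell\in\mathcal K$ for $-4\ell\leqslant t\leqslant T+4\ell$.

The map $\cT(U)$ is far from surjective. It becomes surjective modulo the kernel of $\cL$.

\begin{lm}\label{reduce}
There is $\mathring Q=\Os(a^2\lambda_q^{-\ep/2})$ with $\cL(\cT(U_\ell)\mathring Q)=\cL\mathring Z_\ell$. Its value at time $t$ depends only on $U_\ell(t)$ and $\mathring Z_\ell(t)$.
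\end{lm}
\begin{proof}
Write $\mathring Z_\ell=(R,e,f,v)$ and evaluate $n,u,c,\Gamma$ at $U_\ell$. With $\cR$ as in Appendix \ref{AA}, put
\[
\Sigma=\tfrac13e\Id+\cR\Div\big(R-(\tfrac13+\Gamma)e\Id\big),\qquad\mathbf j=-nc\,(v+\nabla\psi),
\]
where $\psi$ is the mean-free solution of
\begin{equation}\label{ell}
\Div(nc^2\nabla\psi)=\Div\big(eu+(\Sigma+\Gamma e\Id)u-f-nc^2v\big).
\end{equation}
Then $\tr\Sigma=e$, and \eqref{defT} shows that $\mathring Q=(\Sigma,\mathbf j)$ satisfies the required identity.

Let $\alpha=\ep/3<\beta$. Say that $F$ has size $A$ if $\sup_t\|\partial^kF\|_{C^\alpha(\T^3)}\leqslant C_kA\ell^{-k}$ for all $k$. Smooth functions of $U_\ell$ have size $1$ by \eqref{ind1}, and $\mathring Z_\ell$ has size $A=a^2\lambda_q^{-\ep}\ell^{-\alpha}$. Hence $\Sigma$ has size $A$. The coefficient $nc^2$ is uniformly positive and uniformly bounded in $C^\alpha$. Differentiate \eqref{ell} $k$ times and apply the Schauder estimate for equations in divergence form. Induction on $k$ shows that $\nabla\psi$ has size $A$. Finally $\ell^{-\alpha}\leqslant\lambda^{\ep/3}\leqslant\lambda_q^{\ep/2}$.
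\end{proof}

The perturbation will realize the field
\begin{equation}\label{target}
Q=(a^2-a_{q+2}^2)\,e_*(n_\ell)Q_{\rm iso}+\mathring Q.
\end{equation}
Note that $a^{-2}Q=\Os(1)$ and $a^{-2}Q=e_*(n_\ell)Q_{\rm iso}+o(1)$.

\section{Construction of the perturbation}\label{S4}

\subsection{Sound waves}
We use the coordinates $X=(-\frac12|u|^2-P'(n),\,u)\in\R^4$ on the state space, and write $U=\cU(X)$ for the inverse map. Let $J(X)$ be the collection of the five space-time currents of mass, momentum and energy:
\[
(n,\ m),\qquad(m,\ m\otimes u+p\Id),\qquad(\eta,\ (\eta+p)u).
\]
The mass current is $\cU$ itself. Primes on $J$, $\cU$, $\Phi$ and $\Lambda$ denote differentials. For $\xi=(\xi_0,\xi_x)\in\R^4$ let $\tau=\xi_0+u\cdot\xi_x$, and define a symmetric bilinear form $g$ and a vector $\Lambda\in\R^5$ by
\[
g(\xi,\xi)=n\big(|\xi_x|^2-\tau^2/c^2\big),\qquad\Lambda=\big(1,\ u,\ \tfrac12|u|^2+P'(n)\big).
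\]

\begin{lm}\label{algebra}
Let $\cN(\xi,\zeta)=(\xi+\zeta)\cdot\cU''[\xi,\zeta]$. Then
\begin{align}
\xi\cdot J'[\xi]&=\Lambda\,g(\xi,\xi),\label{id1}\\
(\xi+\zeta)\cdot J''[\xi,\zeta]&=\Lambda\,\cN(\xi,\zeta)+\Lambda'[\zeta]\,g(\xi,\xi)+\Lambda'[\xi]\,g(\zeta,\zeta).\label{id2}
\end{align}
If $\tau=-c|\xi_x|\ne0$ and $\omega=\xi_x/|\xi_x|$, then
\begin{equation}\label{id3}
\tfrac12\Phi''\big[\cU'\xi,\cU'\xi\big]=n|\xi_x|^2\,\cT(U)Q_\omega .
\end{equation}
\end{lm}
\begin{proof}
Since $P''=c^2/n$, the variation $\dot X=\xi$ gives $\dot u=\xi_x$ and $\dot n=-n\tau/c^2$. The mass component of $\xi\cdot J'[\xi]$ is $\tau\dot n+n|\xi_x|^2=g(\xi,\xi)$. The momentum component is $u\,g(\xi,\xi)+(n\tau+c^2\dot n)\xi_x$, and the last term vanishes. The energy current is $(-X_0n-p,\,-X_0m)$, so its component is $-X_0\,g(\xi,\xi)-(n\tau+c^2\dot n)\xi_0$. This proves \eqref{id1}.

Differentiate \eqref{id1} with respect to $X$ in the direction $\zeta$, exchange $\xi$ and $\zeta$, and add. This gives \eqref{id2} with some scalar in place of $\cN$. The first component of $\Lambda$ is constant, so that scalar is $\cN$.

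For \eqref{id3} we may take $|\xi_x|=1$. Along the line $U+t\,\cU'\xi$ the density is $n(1+t/c)$ and the velocity is $u+t\omega/(1+t/c)$. The coefficients of $t^2$ in the four components of $\Phi$ are then
\[
n(\omega\otimes\omega+\Gamma\Id),\qquad n,\qquad n\big(u+(\omega\cdot u)\omega+\Gamma u+c\omega\big),\qquad-\omega/c.\qedhere
\]
\end{proof}

From now on $g$, $\cN$, $\Lambda$ and all differentials are evaluated at the mollified state $U_\ell=\cU(X_\ell)$.

\subsection{Cutoffs, directions and phases}
For $I\in\Z\times(\Z/\frac{2\pi}\ell\Z)^3$, the \emph{cell} $I$ is the open space-time cube of side $2\ell$ centered at $(t_I,x_I)=\ell I$. We keep only the cells that meet $[0,T]\times\T^3$. By rescaling and translating a fixed function, we obtain cutoffs $\chi_I=\Os(1)$, compactly supported in the cells, with $\sum_I\chi_I^2=1$ on $[0,T]\times\T^3$. The class of $I$ modulo $2$ is its \emph{color}. There are $16$ colors, and distinct cells of the same color are disjoint.

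To each color we assign the $12$ vertices of a regular icosahedron inscribed in $\mathbb S^2$, in such a way that all $192$ directions $\omega_\nu$, $1\leqslant\nu\leqslant192$, are distinct. For one icosahedron, the $Q_{\omega_\nu}$ have mean $Q_{\rm iso}$. They also span $\Sym\times\R^3$. Indeed, the vertices come in antipodal pairs, and the six matrices $\omega\otimes\omega$ have an invertible Gram matrix, with entries $1$ on the diagonal and $\frac15$ off it. Hence for each color there are linear functionals $M_\nu$ with
\begin{equation}\label{geom}
Y=\sum_\nu M_\nu(Y)\,Q_{\omega_\nu}\quad\text{for all }Y\in\Sym\times\R^3,\qquad M_\nu(Q_{\rm iso})=\tfrac1{12}.
\end{equation}

We shall fix a large constant $L$ and then a small constant $\rho_0$, both independent of $q$ and $\lambda_0$. The direction $\omega_\nu$ gets the wave number $k_\nu=L^\nu$. In the cap $\{\omega\in\mathbb S^2:|\omega-\omega_\nu|\leqslant\rho_0\}$ we choose a maximal $\delta$-separated set. It has $N_\nu\approx\delta^{-2}$ points.

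A \emph{beam} is a pair $(I,\nu)$ in which $\omega_\nu$ belongs to the color of $I$. An index $j\in\cJ_q$ consists of a beam and a point $\omega_j$ of the corresponding separated set. Each point of space-time lies in the cells of at most $192$ beams, and distinct beams with overlapping cells have distinct $\nu$.

On the cell $I$, and for $\omega\in\mathbb S^2$, let $\theta_{I,\omega}$ solve the eikonal equation
\[
\partial_t\theta+u_\ell\cdot\nabla\theta+c(n_\ell)|\nabla\theta|=0,\qquad\theta(t_I,x)=\omega\cdot(x-x_I).
\]
Let $n_I,u_I,c_I$ be the values at the center of the cell, and put $\xi_I^0(\omega)=(-u_I\cdot\omega-c_I,\,\omega)$. Rescale the cell to unit size. By \eqref{moll}, the coefficients are then $O(\ell^\beta)$-close to constants in every $C^k$ norm on a fixed neighborhood. By the method of characteristics, the solution exists on the cell and is $O(\ell^\beta)$-close to the linear one, in every $C^k$ norm jointly in the rescaled variables and $\omega$. Thus
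\begin{equation}\label{eik}
\begin{aligned}
\partial\theta_{I,\omega}&=\xi_I^0(\omega)+\Os(\ell^\beta),\\
\partial\theta_{I,\omega}-\partial\theta_{I,\omega'}&=\xi_I^0(\omega)-\xi_I^0(\omega')+\Os(\ell^\beta|\omega-\omega'|).
\end{aligned}
\end{equation}
For $j$ in the beam $(I,\nu)$ put $\Theta_j=k_\nu\theta_{I,\omega_j}$ and $\xi_j=\partial\Theta_j$. Then $g(\xi_j,\xi_j)=0$.

\subsection{New building blocks}
A \emph{word} is a nonzero vector $S=(s_j)\in\{0,\pm1\}^{\cJ_q}$. We write $j\in S$ if $s_j\ne0$. The length $|S|$ is the number of such $j$, and the charge is $\ch S=\sum_js_j$. For $z\in(\mathbb S^1)^{\cJ_q}$ put
\[
\xi_S=\sum_js_j\xi_j,\qquad z^S=\prod_jz_j^{s_j},\qquad\bfe_S=z^S\exp\Big(i\lambda\sum_js_j\Theta_j\Big).
\]
We regard the $z_j$ as independent and uniformly distributed, so that the $z^S$ are orthonormal.

If $S$ lies in one beam, $d_S$ denotes the diameter of $\{\omega_j:j\in S\}$. Two words $S_1,S_2$ in the same beam are \emph{separated} if the distance between their sets of directions exceeds $L\max\{d_{S_1},d_{S_2}\}$. Otherwise they are \emph{close}. We define two families of words.
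\begin{itemize}
\item The family $\cA$ of \emph{active} words is defined recursively. It contains the words of length one. It contains $S=S_1+S_2$ whenever $S_1,S_2\in\cA$ are separated, $\ch S\ne0$ and $|S|\leqslant K$.
\item The family $\cB$ of \emph{terminal} words consists of sums $S=S_1+S_2$ with $S_1,S_2\in\cA$ of two kinds. Either $S_1,S_2$ are separated and $\ch S=0$, and then $S$ is called \emph{neutral}. Or they lie in distinct beams with overlapping cells, and then we set $d_S=1$.
\end{itemize}
We call $S_1,S_2$ the \emph{parents} of $S$. They are unique up to order. This is clear for two beams. In one beam, suppose there were two different splittings into separated parts. Then each splitting has a part that meets both parts of the other. So the gap of each splitting is at most the largest diameter in the other, and is therefore smaller than the other gap, which is absurd.

Put $\rho_S=d_S$ for neutral words and $\rho_S=1$ for all other words. Then $\delta\leqslant\rho_S\leqslant1$. Statements about $\xi_S$ refer to the intersection of the cells involved in $S$.

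\begin{lm}[Non-resonance]\label{nonres}
Let $L$ be large and then $\rho_0$ small. For every $S\in\cA\cup\cB$,
\begin{equation}\label{nr1}
\xi_S=\Os(\rho_S),\qquad|\xi_{S,x}|^2-\xi_{S,0}^2\gtrsim\rho_S^2 .
\end{equation}
If $|S|\geqslant2$, then also
\begin{equation}\label{nr2}
g(\xi_S,\xi_S)=\Os(d_S^2),\qquad|g(\xi_S,\xi_S)|\gtrsim d_S^2 .
\end{equation}
\end{lm}
\begin{proof}
Let $i,j$ lie in the beam $(I,\nu)$. Both covectors are null for $g$, so \eqref{eik} gives
\begin{equation}\label{gij}
g(\xi_i,\xi_j)=-\tfrac12g(\xi_i-\xi_j,\xi_i-\xi_j)=-\tfrac12k_\nu^2n_I|\omega_i-\omega_j|^2\big(1+\Os(\ell^\beta)\big).
\end{equation}
Let $S$ have separated parents at distance $d$. Distances between points of different parents are $d(1+O(L^{-1}))$, and distances inside a parent are at most $d/L$. Summing \eqref{gij} with the signs $s_is_j$, we get
\[
g(\xi_S,\xi_S)=-k_\nu^2n_Id^2\big(\ch S_1\ch S_2+O(K^2/L)+\Os(\ell^\beta)\big),
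\]
where the term $O(K^2/L)$ is a constant. The charges are nonzero integers, so \eqref{nr2} holds for $L\gg K^2$.

Let the parents lie in beams $(I,\nu)$ and $(I',\nu')$. The states at the two centers differ by $O(\ell^\beta)$. Hence
\[
g(\xi_S,\xi_S)=-k_\nu k_{\nu'}n_I\ch S_1\ch S_2\,|\omega_\nu-\omega_{\nu'}|^2+O_{K,L}(\rho_0)+\Os(\ell^\beta),
\]
and \eqref{nr2} holds for small $\rho_0$.

For \eqref{nr1}, recall that $|u_I|+c_I$ is less than $1$ by a fixed margin. If $S$ is active, then
\[
\xi_S=k_\nu\ch S\,\big(\xi_I^0(\omega_\nu)+O(K\rho_0)+\Os(\ell^\beta)\big).
\]
If $S$ involves two beams and $S_1$ has the larger wave number, the same formula holds with $\ch S_1$ in place of $\ch S$ and an additional error $O(K/L)$. Both cases give \eqref{nr1}. If $S$ is neutral, let $\varpi=\sum s_j\omega_j$. Since $\ch S_1=-\ch S_2\ne0$, we have $|\varpi|\approx d_S$. By the second line of \eqref{eik},
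\[
\xi_S=k_\nu(-u_I\cdot\varpi,\ \varpi)+\Os(\ell^\beta d_S),
\]
and \eqref{nr1} follows from $|u_I|<1$.
\end{proof}

Let $\gamma_{I\nu}=\Os(1)$ be real weights, to be chosen below. We define real amplitudes $\phi_S$ and numbers $w_S$ recursively. If $S$ has the single entry $s_j=\pm1$, with $j$ in the beam $(I,\nu)$, then
\[
\phi_S=\pm\frac{a\,\chi_I\gamma_{I\nu}}{k_\nu\sqrt{2N_\nu}},\qquad w_S=a\delta .
\]
If $S\in\cA\cup\cB$ has parents $S_1,S_2$, then
\begin{equation}\label{phiS}
\phi_S=-\phi_{S_1}\phi_{S_2}\frac{\cN(\xi_{S_1},\xi_{S_2})}{g(\xi_S,\xi_S)},\qquad w_S=w_{S_1}w_{S_2}\frac{\rho_S^2}{d_S^2}.
\end{equation}
Thus $w_S=w_{S_1}w_{S_2}$ for terminal words, and $w_S\geqslant w_{S_1}w_{S_2}$ always. Since $\cN(\xi_{S_1},\xi_{S_2})=\Os(\rho_S)$, Lemma \ref{nonres} and induction give
\begin{equation}\label{phibd}
\phi_S=\Os(w_S/\rho_S),\qquad\phi_{-S}=-\phi_S .
\end{equation}

\begin{lm}[Counting]\label{count}
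For every index $j$, every $1\leqslant l\leqslant K$ and every $d\geqslant\delta$,
\begin{equation}\label{c1}
\sum_{S\in\cA,\ j\in S,\ |S|=l}w_S^2\lesssim a^2\delta^2\lambda^{-2\ep(l-1)},\qquad
\sum_{S\in\cA,\ j\in S,\ d_S\geqslant d}w_S^2\lesssim a^4\delta^2d^{-2}.
\end{equation}
Consequently, when the sums are restricted to the beams whose cells contain a given point,
\begin{equation}\label{c2}
\sum_\cA w_S^2\lesssim a^2,\qquad\sum_\cB w_S^2\lesssim a^4,\qquad\sum_\cA w_S^2d_S\lesssim a^3,\qquad\sum_\cA w_S^2d_S^2\lesssim a^4\log\lambda .
\end{equation}
\end{lm}
\begin{proof}
The directions in a beam are $\delta$-separated points of a two-dimensional sphere. Hence, for $d\geqslant\delta/2$,
\begin{equation}\label{lattice}
\sum_{i:\ |\omega_i-\omega_j|\geqslant d}|\omega_i-\omega_j|^{-4}\lesssim\delta^{-2}d^{-2}.
\end{equation}
The first bound in \eqref{c1} is clear for $l=1$. For $l\geqslant2$, label the parents so that $j\in S_1$, and pick $i\in S_2$. Then $d_S/2\leqslant|\omega_i-\omega_j|\leqslant d_S$. By induction and \eqref{lattice}, the sum is at most a constant times
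\[
(a^2\delta^2)^2\lambda^{-2\ep(l-2)}\delta^{-4}=a^2\delta^2\lambda^{-2\ep(l-1)} .
\]
If $d_S\geqslant d$, only indices with $|\omega_i-\omega_j|\geqslant d/2$ occur, which gives the second bound. To obtain \eqref{c2}, sum over the $O(\delta^{-2})$ indices $j$ of a beam and over dyadic $d\geqslant\delta$, and use $a\leqslant\delta$.
\end{proof}

\subsection{Choice of the weights}
For each active word fix an index $j(S)\in S$, and let $\hat\omega_j=\xi_{j,x}/|\xi_{j,x}|$.

\begin{lm}\label{weights}
If $\rho_0$ is small enough, there are weights $\gamma_{I\nu}=\Os(1)$ such that
\begin{equation}\label{match}
\sum_{S\in\cA}n_\ell\,\phi_S^2\,(\ch S)^2\,|\xi_{j(S),x}|^2\,Q_{\hat\omega_{j(S)}}=Q .
\end{equation}
\end{lm}
\begin{proof}
If $S\in\cA$ lies in the beam $(I,\nu)$, then $\phi_S$ equals $(\chi_I\gamma_{I\nu})^{|S|}$ times a function that is $\Os(w_S)$ and does not depend on the weights. So the left side of \eqref{match} is
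\[
a^2\sum_I\chi_I^2\Big\{\sum_\nu\sum_{l=1}^K\chi_I^{2l-2}\gamma_{I\nu}^{2l}H_{I\nu l}\Big\},
\]
with coefficients $H_{I\nu l}$ independent of the weights. The coefficient $H_{I\nu1}$ is the average over the beam of $n_\ell k_\nu^{-2}|\xi_{j,x}|^2Q_{\hat\omega_j}$. By \eqref{eik}, it is $\Os(1)$ and
\[
|H_{I\nu1}-n_\ell Q_{\omega_\nu}|\leqslant C_0\rho_0+o(1),
\]
where $C_0$ does not depend on $\rho_0$. For $l\geqslant2$, \eqref{c1} gives $H_{I\nu l}=\Os(\lambda^{-2\ep})$.

It suffices to make each expression in braces equal to $a^{-2}Q$ on its cell. Set $\gamma_{I\nu}^2=M_\nu(Y)$. By \eqref{geom}, the equation becomes
\[
n_\ell Y+\Pi(t,x,Y)=a^{-2}Q .
\]
Here $\Pi$ is a polynomial in $Y$ whose coefficients are $\Os(1)$ and are bounded by $C_0'\rho_0+o(1)$, again with $C_0'$ independent of $\rho_0$. Take a small fixed ball around $n_\ell^{-1}e_*(n_\ell)Q_{\rm iso}$ on which all $M_\nu$ are uniformly positive. By \eqref{target} and the contraction principle, the equation has a unique solution in this ball. Differentiating the equation gives $Y=\Os(1)$, and hence $\gamma_{I\nu}=\Os(1)$.
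\end{proof}

The constants $L$ and $\rho_0$ are now fixed.

\subsection{The definition of the perturbation}
Unless stated otherwise, sums over $S$ run over $\cA\cup\cB$. The model perturbation is the real field
\[
\tilde X=\sum_S\phi_S\,\xi_S\,\bfe_S .
\]
For a smooth function $F$ of $X$, put
\[
F_S=\phi_SF'[\xi_S]+\phi_{S_1}\phi_{S_2}F''[\xi_{S_1},\xi_{S_2}],\qquad
\overline F=\frac12\sum_{S\in\cA}\phi_S^2F''[\xi_S,\xi_S].
\]
Here and below, terms involving parents are omitted when $|S|=1$. We have $F_S=F_{-S}=\Os(w_S)$ and $\overline F=\Os(a^2)$. By \eqref{id1}, \eqref{id2} and \eqref{phiS},
\begin{equation}\label{top}
\xi_S\cdot J_S=\phi_{S_1}\phi_{S_2}\Big(\Lambda'[\xi_{S_2}]\,g(\xi_{S_1},\xi_{S_1})+\Lambda'[\xi_{S_1}]\,g(\xi_{S_2},\xi_{S_2})\Big).
\end{equation}
In particular, the mass component vanishes: $\xi_S\cdot\cU_S=0$.

The actual perturbation $\tilde V=(\tilde n,\tilde m,\tilde E,\tilde B)$ comes from the potentials
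\[
(\tilde\Psi,\tilde A)=-\sum_S\frac{\cU_S}{\lambda^2\big(|\xi_{S,x}|^2-\xi_{S,0}^2\big)}\,\bfe_S
\]
through the formulas
\[
\tilde E=-\partial_t\tilde A-\nabla\tilde\Psi,\qquad\tilde B=\nabla\times\tilde A,\qquad
\tilde n=-\Div\tilde E,\qquad\tilde m=\partial_t\tilde E-\nabla\times\tilde B .
\]
Adding $\tilde V$ to $V_q$ preserves the continuity equation and the Maxwell equations exactly.

\section{Estimates on the perturbation}\label{S5}

We shall apply Lemma \ref{random} to a bounded number of random sums, whose coefficients are determined by $(V_q,Z_q)$. The set $\Omega$ in Proposition \ref{P1} is the set of $z$ for which all the resulting bounds hold. Its probability is at least $1-C\lambda^{-2}\geqslant1-\lambda^{-1}$.

Mostly we use the following case of the lemma. Let $b_S=\Os(\beta_S)$ be supported in the cells of $S$, for distinct words $S$ of length at most $2K$, and suppose that $\sum\beta_S^2\lesssim A^2$ at each point. By orthonormality,
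\begin{equation}\label{sum}
\sum b_S\bfe_S=\Of(A\lambda^\ep).
\end{equation}
In particular, the sum is negligible if $A\leqslant a^2\delta$.

Define
\[
r_S=\frac{w_S}{\lambda\ell\rho_S}+w_{S_1}w_{S_2}(d_{S_1}+d_{S_2}).
\]
By \eqref{rel}, \eqref{c2} and $\rho_S\geqslant\delta\geqslant a$, at each point we have $\sum w_S^2\rho_S^{-2}\lesssim a^2$ and $\sum r_S^2\lesssim a^6\log\lambda$. Hence
\begin{equation}\label{neg}
\sum_S\Os(r_S)\,\bfe_S\quad\text{is negligible.}
\end{equation}
For an active word, $g(\xi_S,\xi_S)=\Os(d_S^2)$, and this includes length one, where both sides vanish. Since $d_{S_1},d_{S_2}\leqslant\rho_S$, \eqref{top} gives
\begin{equation}\label{top2}
\xi_S\cdot J_S=\Os(\rho_Sr_S).
\end{equation}

\begin{lm}\label{pert}
We have $\tilde X,\tilde U=\Of(\delta)$ and $\tilde E,\tilde B=\Of(\delta/\lambda)$. Moreover,
\begin{equation}\label{Utilde}
\tilde U=\sum_S\big(\cU_S+\Os(r_S)\big)\bfe_S,\qquad\tilde A=\sum_S\Os(r_S)\,\bfe_S .
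\end{equation}
\end{lm}
\begin{proof}
By \eqref{nr1}, the coefficients of the potentials are $\Os(w_S(\lambda\rho_S)^{-2})$, which gives the formula for $\tilde A$. A derivative costs $\lambda\rho_S$ when it falls on $\bfe_S$, and $\ell^{-1}\leqslant\lambda\rho_S$ otherwise. So the coefficients of $\tilde E$ and $\tilde B$ are $\Os(w_S/(\lambda\rho_S))$. Next,
\[
\tilde U=(\Delta-\partial_t^2)(\tilde\Psi,\tilde A)+(\partial_t,-\nabla)\big(\partial_t\tilde\Psi+\Div\tilde A\big).
\]
Since $\xi_S\cdot\cU_S=0$, the terms of top order in $\lambda$ add up to $\sum\cU_S\bfe_S$. The other terms have coefficients $\Os(w_S/(\lambda\ell\rho_S))$. This proves \eqref{Utilde}, and the remaining bounds follow from \eqref{sum}.
\end{proof}

The next lemma is the central estimate.

\begin{lm}\label{taylor}
For $F=\cU$ and for $F=\Phi\circ\cU$,
\[
F(X_\ell+\tilde X)=F(X_\ell)+\overline F+\sum_SF_S\bfe_S+\Of(\delta^3).
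\]
\end{lm}
\begin{proof}
Expand $F$ to second order. The Taylor remainder is negligible because $\tilde X=\Of(\delta)$. The terminal part of $\tilde X$ is $\Of(a\delta)$ by \eqref{c2} and \eqref{sum}, so every quadratic term containing it is negligible. What remains of the quadratic term is
\[
\frac12\sum_{S,S'\in\cA}\phi_S\phi_{S'}F''[\xi_S,\xi_{S'}]\,\bfe_S\bfe_{S'},
\]
with coefficients $\Os(w_Sw_{S'})$. The pairs that are parents of a word in $\cA\cup\cB$, together with the linear term, give $\sum F_S\bfe_S$. The other nonzero terms come from pairs in a single beam, and are of two kinds.

\emph{Separated pairs with $|S|+|S'|>K$.} Distinct unordered pairs have distinct sums $S+S'$. By \eqref{c1},
\[
\sum w_S^2w_{S'}^2\lesssim a^4\lambda^{-2\ep(K-1)}\leqslant a^6 ,
\]
so their contribution is negligible by \eqref{sum}.

\emph{Close pairs.} Let $W$ be their contribution. Only the pairs with $S'=-S$ contribute to the expectation, so $\mathbb EW=\overline F$. We claim that at each point, for $k\leqslant K+1$,
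\begin{equation}\label{var}
\operatorname{Var}(\partial^kW)\lesssim(a^2\delta)^2\lambda^{2k}.
\end{equation}
By Lemma \ref{random}, this shows that $W-\overline F$ is negligible, and completes the proof.

Each derivative multiplies the bound for each term by $O(\lambda)$ and does not change its dependence on $z$. It is therefore enough to give the argument for $k=0$, and for one beam.

If $S$ and $S'$ both have length one, then $S'=\pm S$. The pairs with $S'=S$ are the second harmonics. They are orthogonal, and their total variance is $O(\delta^{-2}(a\delta)^4)=O(a^4\delta^2)$.

For the other pairs we may assume by symmetry that $d_S\geqslant d_{S'}$. Fix a dyadic $d\geqslant\delta$ and consider the pairs with $d\leqslant d_S<2d$. Using a maximal $d$-separated set of centers, divide the indices of the beam into $O(d^{-2})$ groups $G$, each within distance $d$ of its center. Let $W_G$ be the sum over the pairs with $j(S)\in G$. For such a pair, all indices of $S$ and $S'$ lie within $O(Ld)$ of the center. There are $O(d^2\delta^{-2})$ such indices. By \eqref{c1}, the words $S$ and $S'$ that occur in $W_G$ satisfy
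\[
\sum w_S^2\lesssim a^4,\qquad\sum w_{S'}^2\lesssim a^2d^2 .
\]
As a function of $z$, the sum $W_G$ has Fourier coefficients dominated by a constant times those of $(\sum w_Sz^S)(\sum w_{S'}z^{S'})$. Parseval's identity, H\"older's inequality and \eqref{hyper} give
\[
\|W_G\|_{L^2(dz)}\lesssim\Big\|\sum w_Sz^S\Big\|_{L^4(dz)}\Big\|\sum w_{S'}z^{S'}\Big\|_{L^4(dz)}\lesssim a^3d .
\]
Each $W_G$ is independent of all but $O(1)$ of the others. Hence $\operatorname{Var}\sum_GW_G\lesssim d^{-2}\cdot a^6d^2=a^6$. There are $O(\log\lambda)$ dyadic scales, so these pairs have total standard deviation $O(a^3\log\lambda)$. This is at most $a^2\delta$, which proves \eqref{var}.
\end{proof}

\begin{pp}\label{flux}
With $Q$ as in \eqref{target},
\[
\Phi(U_q+\tilde U)-\Phi(U_q)=\cT(U_\ell)Q+\sum_S(\Phi\circ\cU)_S\,\bfe_S+\Of(\delta^3).
\]
\end{pp}
\begin{proof}
By \eqref{moll} we may replace $U_q$ by $U_\ell$. By \eqref{Utilde}, \eqref{neg} and Lemma \ref{taylor},
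\[
U_\ell+\tilde U=\cU(X_\ell+\tilde X)-\overline{\cU}+\Of(\delta^3).
\]
Since $\overline\cU=\Os(a^2)$ and $\tilde X=\Of(\delta)$, it follows that
\[
\Phi(U_\ell+\tilde U)=(\Phi\circ\cU)(X_\ell+\tilde X)-\Phi'[\overline\cU]+\Of(\delta^3).
\]
Apply Lemma \ref{taylor} again. By the chain rule, the non-oscillating part of the increment is
\[
\overline{\Phi\circ\cU}-\Phi'[\overline\cU]=\frac12\sum_{S\in\cA}\phi_S^2\,\Phi''\big[\cU'\xi_S,\cU'\xi_S\big].
\]
By \eqref{eik}, $\xi_S=(\ch S)\xi_{j(S)}+\Os(d_S)$ for active $S$. By \eqref{c2}, replacing $\xi_S$ by $(\ch S)\xi_{j(S)}$ changes the sum by $\Os(a^3)$. After this replacement the sum equals $\cT(U_\ell)Q$, by \eqref{id3} and \eqref{match}.
\end{proof}

\section{Definition and estimates of the new errors}\label{S6}

\subsection{Bifurcation term}
Fix a smooth function $\vartheta(t)$ that vanishes on $[0,T_1]$ and has $\vartheta(T)=1$. For the given sign $s$, put
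\[
E^\sharp=-2sa^3\vartheta(t)(\sin x_1,0,0),\qquad V^\sharp=(-\Div E^\sharp,\ \partial_tE^\sharp,\ E^\sharp,\ 0).
\]
Then $\hat V=V_q+\tilde V+V^\sharp$ satisfies the continuity and Maxwell equations, and $V^\sharp$ and $\partial V^\sharp$ are negligible.

\subsection{Oscillation, transport and electromagnetic errors}

\begin{lm}\label{errors}
There are negligible $Z^{(1)}$, $G_1$ and $G_2$ such that
\[
\cE(\hat V)-\cE(V_q)=\cL\big(\cT(U_\ell)Q+Z^{(1)}\big)+(G_1,G_2,0).
\]
\end{lm}
\begin{proof}
The contributions of $V^\sharp$ have the stated form. In the source terms of the momentum and energy equations, every product containing $\tilde E$, $\tilde B$, $E_q-E_\ell$ or $B_q-B_\ell$ is negligible, by Lemma \ref{pert}, \eqref{moll} and \eqref{rel}. By Proposition \ref{flux}, it remains to treat the three expressions
\begin{align*}
O_1&=\partial_t\tilde m+\Div\sum_S(m\otimes u+p\Id)_S\,\bfe_S+\kappa(\tilde nE_\ell+\tilde m\times B_\ell),\\
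O_2&=\partial_t\sum_S\eta_S\,\bfe_S+\Div\sum_S\big((\eta+p)u\big)_S\,\bfe_S+\kappa\,\tilde m\cdot E_\ell,\\
O_3&=\nabla\times\Big(\sum_S\phi_S\,\xi_{S,x}\,\bfe_S-\kappa\tilde A\Big).
\end{align*}
In $O_3$ we have used that $u$ is a linear function of $X$.

Insert \eqref{Utilde} into $O_1$ and $O_2$. The terms in which the derivative falls on $\bfe_S$, without the corrections $\Os(r_S)$, have as coefficients the momentum and energy components of $i\lambda\,\xi_S\cdot J_S$. By \eqref{top2} these are $\Os(\lambda\rho_Sr_S)$. The time derivative of the corrections has coefficients of the same size. All other terms have coefficients $\Os(w_S/\ell)$, and $w_S/\ell\leqslant\lambda\rho_Sr_S$. Thus
\[
O_1,\ O_2=\sum_S\Os(\lambda\rho_Sr_S)\,\bfe_S .
\]
By Lemma \ref{antidiv} and \eqref{neg}, each of them is the divergence of a negligible field plus a negligible function. For $O_1$ that field is a symmetric matrix.

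For $O_3$, write
\[
\phi_S\,\xi_{S,x}\,\bfe_S=\nabla\Big(\frac{\phi_S\bfe_S}{i\lambda}\Big)-\frac{\nabla\phi_S}{i\lambda}\,\bfe_S .
\]
By \eqref{phibd}, $\nabla\phi_S/\lambda=\Os(r_S)$. Together with \eqref{Utilde} and \eqref{neg}, this shows that $O_3$ is the curl of a negligible field. Finally we take real parts.
\end{proof}

\subsection{Time corrector}
The force $G_1$ need not have mean zero. Let $y(t)\in\R^3$ solve
\[
\ddot y+\kappa\langle h\rangle y=-\langle G_1\rangle,\qquad y(0)=\dot y(0)=0 .
\]
Then $y$, $\dot y$ and $\ddot y$ are negligible. Define
\[
V_{q+1}=\hat V+(0,\dot y,y,0).
\]
The continuity and Maxwell equations still hold. The difference $\Phi(U_{q+1})-\Phi(\hat U)$ is negligible, and so is the change in $\kappa\,m\cdot E$. The remaining change in the momentum equation is
\[
\ddot y+\kappa(\hat ny+\dot y\times\hat B).
\]
Gauss's law gives $\langle\hat n\rangle=\langle h\rangle$. Also $\kappa\langle\hat B\rangle=0$, since both $\kappa B_q$ and $\tilde B$ are curls. So this change is negligible and has mean $-\langle G_1\rangle$.

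Therefore the identity of Lemma \ref{errors} holds with $V_{q+1}$ in place of $\hat V$, for new negligible $Z^{(1)},G_1,G_2$, and now $\langle G_1\rangle=0$. Hence $(G_1,G_2,0)=\cL Z^{(2)}$, where
\[
Z^{(2)}=\Big(\cR G_1,\ \int_0^t\langle G_2\rangle\,dt',\ \nabla\Delta^{-1}(G_2-\langle G_2\rangle),\ 0\Big)
\]
is negligible.

\subsection{New defect}
We have shown that
\[
\cE(V_{q+1})+\cL\big(Z_q-\cT(U_\ell)Q-Z^{(1)}-Z^{(2)}\big)=0 .
\]
By \eqref{target} and Lemma \ref{reduce},
\[
\cL\big(\cT(U_\ell)Q\big)=\cL\big((a^2-a_{q+2}^2)Z_*(U_\ell)+\mathring Z_\ell\big).
\]
So $(V_{q+1},Z_{q+1})$ is a relaxed flow with dissipation $D$ if we set $Z_{q+1}=a_{q+2}^2Z_*(U_{q+1})+\mathring Z_{q+1}$ and
\begin{equation}\label{Znew}
\mathring Z_{q+1}=a^2\big(Z_*(U_q)-Z_*(U_\ell)\big)+a_{q+2}^2\big(Z_*(U_\ell)-Z_*(U_{q+1})\big)+\big(\mathring Z_q-\mathring Z_\ell\big)-Z^{(1)}-Z^{(2)} .
\end{equation}
Every term here is negligible, by \eqref{moll} and because $U_{q+1}-U_\ell=\Of(\delta)$.

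\section{Proof of the inductive propositions}\label{S7}

\begin{proof}[Proof of Proposition \ref{P1}]
By \eqref{Znew} and \eqref{rel}, for $k\leqslant K$,
\[
\|\mathring Z_{q+1}\|_k\leqslant C\delta^3\lambda^k\leqslant a_{q+2}^2\lambda^{k-\ep},
\]
which is \eqref{ind2} at step $q+1$. By Lemma \ref{pert} and the bounds on $V^\sharp$ and $y$,
\[
\|V_{q+1}-V_q\|_k\lesssim\delta\lambda^k\quad(k\leqslant K),\qquad
\|(E_{q+1}-E_q,\,B_{q+1}-B_q)\|_{k+1}\lesssim\delta\lambda^k\quad(k=0,1).
\]
Interpolation and \eqref{param} give $\|V_{q+1}-V_q\|_*\lesssim\delta\lambda^\beta\leqslant\lambda^{-4\ep}$, which implies \eqref{incr}. Then \eqref{ind1} holds at step $q+1$, because $2\lambda^{-\ep}\leqslant\lambda_q^{-\ep}$ and $\lambda_q^k+C\delta\lambda^k\leqslant\lambda^k$ for $k\geqslant1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
We have $n_{q+1}-n_q=-\Div\tilde E+2sa^3\vartheta(t)\cos x_1$ and $\|\tilde E\|_0\lesssim\delta/\lambda$. An integration by parts gives \eqref{bif}.

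Suppose two flows coincide on $[0,t_*]$. Their mollifications coincide for $t\leqslant t_*-\ell$. A cell that meets $\{t\leqslant t_*-3\ell\}$ is contained in $\{t\leqslant t_*-\ell\}$, so its phases and amplitudes are the same for both flows. The indices and the words do not depend on the flow, and $V^\sharp$ vanishes for $t\leqslant T_1$. Every other operation is local, or acts at a fixed time, or integrates forward from $t=0$. So the new flows coincide on $[0,t_*-3\ell]$.
\end{proof}

\section{Construction of a starting tuple}\label{S8}

The reserve $a_1^2Z_*$ acts as a small change of the pressure law. Since $nc'/c=\Gamma$, we have $ne_*'-e_*=p_*$. So the pressure $p+a_1^2p_*$ has the potential $P+a_1^2e_*$.

Let $V_0$ solve the Euler-Maxwell system with coupling $\kappa$, with this pressure, and with the initial data of $\bar V$. The system is symmetrizable hyperbolic. By continuous dependence of smooth solutions \cite{Kato75}, for large $\lambda_0$ the solution exists on $[0,T]$, and $V_0\to\bar V$ in every $C^k$ as $\lambda_0\to\infty$. In particular, \eqref{ind1} holds for $q=0$.

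The divergence constraints are propagated. For any pressure law, $w=\nabla\times u-\kappa B$ satisfies $\partial_tw=\nabla\times(u\times w)$, so $V_0$ is irrotational. Being smooth, $V_0$ satisfies the energy balance for the modified pressure. In view of \eqref{Zstar}, the pair $(V_0,Z_0)$ with
\[
Z_0=a_1^2Z_*(U_0)+\mathring Z_0,\qquad\mathring Z_0=\Big(0,\ -\mu\int_0^tD_0(t',x)\,dt',\ 0,\ 0\Big)
\]
is a relaxed flow with dissipation $D=\mu D_0$. Once $\lambda_0$ is fixed, \eqref{ind2} holds for all small $\mu>0$.

\section{Proof of the theorems}\label{S9}

\subsection{Proof of Theorem \ref{thm1}}
Take $\kappa=1$. Choose $\lambda_0$ so large that, in addition, $3\sum_q\ell_q<T_1-T_0$ and $2^q<\lambda_{q+1}$ for all $q$. Start from the flow of Section \ref{S8}.

Suppose that at step $q$ we have $2^q$ flows, indexed by $(s_0,\dots,s_{q-1})\in\{\pm1\}^q$. Since $2^q\lambda_{q+1}^{-1}<1$, their sets $\Omega$ have a common point $z$. Apply Proposition \ref{P1} to each flow, with this $z$ and with both signs $s_q$. In this way every $\mathbf s\in\{\pm1\}^{\mathbb N}$ determines a sequence $(V_q,Z_q)$.

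By \eqref{incr}, $V_q$ converges in the norm $\|\cdot\|_*$ to a limit $V^{\mathbf s}$, and $\|V^{\mathbf s}-\bar V\|_*\leqslant\varsigma$ by \eqref{ind1}. By \eqref{ind2}, $Z_q\to0$ uniformly. Hence $V^{\mathbf s}$ satisfies the continuity equation, the Maxwell equations and $\cE(V^{\mathbf s})=0$ in the sense of distributions. So it is an irrotational weak solution of \eqref{EM}, and
\[
\partial_t\eta+\Div\big((\eta+p)u\big)=-m\cdot E-\mu D_0 .
\]
The fields are $C^1$, so Poynting's identity $\frac12\partial_t(|E|^2+|B|^2)+\Div(E\times B)=m\cdot E$ holds. Adding the two equations gives \eqref{energy} with $D=\mu D_0$.

By Proposition \ref{P2} and induction, all flows at step $q$ coincide on $[0,T_1-3\sum_{i<q}\ell_i]$. So all the limits coincide on $[0,T_0]$. Finally, let $\mathbf s$ and $\mathbf s'$ first differ at the index $q$. By \eqref{bif}, for large $\lambda_0$,
\[
\big|\langle(n^{\mathbf s}-n^{\mathbf s'})(T)\cos x_1\rangle\big|\geqslant2a_{q+1}^3-2\sum_{i\geqslant q+2}a_i^3-2\sum_{i\geqslant q+1}\lambda_i^{-1}>0 .
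\]
Thus the solutions are pairwise distinct.\qed

\subsection{Proof of Theorem \ref{thm2}}
For $A>0$, the change of variables $t\mapsto At$, $u\mapsto u/A$, $p\mapsto p/A^2$ preserves the Euler equations and irrotationality. It multiplies the dissipation by a positive constant and changes the H\"older norms by bounded factors. Taking $A$ large, we may assume \eqref{sublum}.

Put $h=\langle\bar n\rangle$, which is constant in time. Let $(\bar E,\bar B)$ be the smooth solution of the linear Maxwell equations with current $\bar m$ and initial data $\big(\nabla\Delta^{-1}(h-\bar n(0)),\,0\big)$. The proof of Theorem \ref{thm1} now applies with $\kappa=0$. In the limit, $\cE(V)=0$ consists of the Euler momentum equation, the energy balance with $D=\mu D_0$, and $\nabla\times u=0$. We discard the auxiliary fields. The solutions remain distinct because their densities are distinct.\qed

\appendix
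\section{Inverse divergence operators}\label{AA}

We use the operator $\cR$ of \cite{DS13}. It is a Fourier multiplier on $\T^3$, smooth away from the origin and homogeneous of degree $-1$. It maps vector fields to symmetric trace-free matrices, and $\Div\cR F=F-\langle F\rangle$. Both $\cR$ and $\nabla\Delta^{-1}$ have integrable kernels, so they preserve the classes $\Of(A)$. The operator $\cR\Div$ is bounded on $C^\alpha(\T^3)$ for $0<\alpha<1$.

\begin{lm}\label{antidiv}
Let $S\in\cA\cup\cB$, and let $F=\Os(A)$ be a scalar or vector function supported in the cells of $S$. Then
\[
F\bfe_S=\Div(G\bfe_S)+H\bfe_S,\qquad G,H=\Os\big(A/(\lambda\rho_S)\big).
\]
Here $G$ and $H$ are independent of $z$ and supported in the support of $F$. If $F$ is a vector, then $G$ is a symmetric matrix.
\end{lm}
\begin{proof}
Write $\zeta=\xi_{S,x}$. By \eqref{nr1}, $\zeta=\Os(\rho_S)$ and $|\zeta|\gtrsim\rho_S$. In the scalar case and in the vector case, respectively, put
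\[
G_1=\frac{F\zeta}{i\lambda|\zeta|^2},\qquad
G_1=\frac1{i\lambda}\Big(\frac{F\otimes\zeta+\zeta\otimes F}{|\zeta|^2}-\frac{(F\cdot\zeta)\,\zeta\otimes\zeta}{|\zeta|^4}\Big).
\]
Then $G_1=\Os(A/(\lambda\rho_S))$ and $F\bfe_S=\Div(G_1\bfe_S)-(\Div G_1)\bfe_S$. Since $\lambda\ell\rho_S\geqslant a^{-1}$, we have $\Div G_1=\Os(aA)$. After $\lceil1/\sigma\rceil$ repetitions the remainder is $\Os(A/\lambda)$.
\end{proof}

\section{Random trigonometric sums}\label{AB}

Let $F$ be a trigonometric polynomial on $(\mathbb S^1)^N$ whose frequencies have $\ell^1$ norm at most $d$. For $2\leqslant r<\infty$ and the Haar probability measure,
\begin{equation}\label{hyper}
\|F\|_{L^r}\leqslant(r-1)^{d/2}\|F\|_{L^2},
\end{equation}
independently of $N$. This is the tensorized form of Weissler's theorem \cite{Wei80} that the Poisson operator on the circle with parameter $(r-1)^{-1/2}$ is a contraction from $L^2$ to $L^r$. Inequalities of this type are due to Bonami \cite{Bon70}.

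\begin{lm}\label{random}
Let $F(t,x;z)$ be smooth on $[0,T]\times\T^3$, and a trigonometric polynomial of degree at most $2K$ in $z$. Suppose that $\mathbb E|\partial^kF(t,x)|^2\lesssim A^2\lambda^{2k}$ for all $(t,x)$ and all $k\leqslant K+1$. If $\lambda$ is large, then $F=\Of(A\lambda^\ep)$ outside a set of probability at most $\lambda^{-2}$.
\end{lm}
\begin{proof}
Fix $r>4$ with $\ep r>7$. The Sobolev inequality on cubes of side about $\lambda^{-1}$ gives
\[
\sum_{k\leqslant K}\lambda^{-kr}\|\partial^kF\|_{L^\infty_{t,x}}^r\lesssim\lambda^4\sum_{k\leqslant K+1}\lambda^{-kr}\|\partial^kF\|_{L^r_{t,x}}^r .
\]
By \eqref{hyper} and Fubini's theorem, the right side has expectation $O(\lambda^4A^r)$. By Markov's inequality, the left side exceeds $(A\lambda^\ep)^r$ with probability $O(\lambda^{4-\ep r})$, which is at most $\lambda^{-2}$.
\end{proof}

\end{document}
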